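\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\nn}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ra}{\rightarrow}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Seeds, Tight Closure, and Reduction Modulo Primes}
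\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given an element $f$ and an ideal $I$ of a finitely generated
$\zz$-algebra, consider the primes $p$ for which $f$ lies in the tight
closure of $I$ modulo $p$. We construct one graded domain over
$\zz[1/2]$ in which the sets of primes arising in this way are exactly
the sets of odd primes with recursively enumerable complement. Each of
these sets is also the set of primes at which some finitely generated
algebra is a seed. It follows that membership in characteristic zero
tight closure is $\Sigma^0_2$-complete. It also follows that, in contrast
with positive characteristic, this closure cannot be described by any
effectively axiomatized class of big Cohen-Macaulay algebras.
\end{abstract}

\maketitle

\section{Introduction}

The tight closure theory of M.\ Hochster and C.\ Huneke \cite{HH90} is
defined with the Frobenius endomorphism, but over a complete local domain
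of positive characteristic it has a description in which Frobenius does not
appear. An element $f$ is in $I^*$ if and only if $f\in IB$ for some big
Cohen-Macaulay algebra $B$ \cite{Ho94}. G.\ Dietz \cite{D} called an algebra
a \textit{seed} if it maps to a big Cohen-Macaulay algebra. He proved
that seeds in positive characteristic are stable under tensor products and
base change, and he suggested in \cite[Section 9]{D} that big
Cohen-Macaulay algebras could supply a closure operation of the same kind
for other rings.

In characteristic zero, tight closure is defined by reduction modulo $p$
\cite{HH99}. If $f$ and $I$ are defined over $\zz$, let $\cP(f,I)$ be the
set of primes $p$ such that $f\in I^*$ modulo $p$. Then $f\in I^*$ in
characteristic zero when $\cP(f,I)$ contains all but finitely many primes.
Two basic questions arise. What can the set $\cP(f,I)$ be? Is there a
description of the resulting closure that stays in characteristic zero?

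Brenner and Katzman \cite{BK} showed that $\cP(f,I)$ need be neither
finite nor cofinite. In $\zz[x,y,z]/(x^7+y^7-z^7)$, the element $x^3y^3$ is
in $(x^4,y^4,z^4)^*$ for $p\equiv 3 \pmod 7$ and is not for
$p\equiv 2\pmod 7$. Theirs is the earlier work closest to ours. Brenner and
Monsky \cite{BM} found irregular behavior in a family over $\mathbb{F}_2[t]$,
and Langer \cite{L} surveys the parallel questions about nef line bundles and
semistable vector bundles. Ultraproducts give further versions of tight
closure, big Cohen-Macaulay algebras, and seeds in characteristic zero; see
Schoutens \cite{S03,S04} and Dietz and R.G.\ \cite{DRG}. All of these versions
are again built from reductions modulo $p$.

Our main result, Theorem~\ref{main}, answers the first question. Test
elements show that the primes outside $\cP(f,I)$ can be listed by an
algorithm. We prove that this is the only restriction. There is a single
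graded domain $R$ over $\zz[1/2]$ such that \textit{every} set of odd primes
with recursively enumerable complement equals $\cP(f,I)$ for some homogeneous
$f$ and some homogeneous ideal $I$ that is primary to the irrelevant ideal on
each fiber. After discarding finitely many more primes, we can take $R$ to be a
hypersurface (Corollary~\ref{hyper}). So $\cP(f,I)$ need not have a density,
and there is a tight closure membership in characteristic zero that is
equivalent to the finiteness of the set of twin primes
(Example~\ref{twin}). The same sets occur as the sets of primes at which a
finitely generated algebra is a seed (Corollary~\ref{seedprimes}).

The main result also gives a negative answer to a precise form of the second
question. Theorem~\ref{complexity} shows that tight closure in $R\otimes\qq$
is $\Sigma^0_2$-complete. Thus no algorithm decides it, and neither
membership nor non-membership can be confirmed by a search.
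Theorem~\ref{noclass} shows that no class of algebras defined by a
recursively enumerable list of first-order axioms produces this closure. The
conclusion is the same if ``all but finitely many primes'' is replaced by
``infinitely many primes,'' by a density condition, or by a nonprincipal
ultrafilter.

The proof encodes a Diophantine equation in a comparison between the ordinary
powers of one ideal and the Frobenius powers of another, as in the theory of
$F$-thresholds \cite{HMTW}. Section~\ref{powers} turns that comparison into
one tight closure membership. The ideals are assembled from building
blocks, which we call \textit{detectors}. One block imposes quadratic
inequalities through the cohomology of line bundles on an abelian surface.
Surfaces with round nef cones were used to produce irrational invariants by
Cutkosky \cite{C} and, in Hilbert-Kunz theory, by Brenner \cite{B}. A second
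block is defined over $\zz$, yet modulo $p$ it recognizes the powers of $p$ and
their multiples. It rests on a special case of Han's theorem on syzygy gaps
\cite{Han}, which we prove directly by a derivative argument in the spirit of
Monsky \cite{Mo}. We make no attempt to bound the dimension of $R$, and our
method says nothing about rings of dimension two.

\section{Notation and Background}

Rings are commutative with identity, and $\nn=\{0,1,2,\ldots\}$. In
characteristic $p$, the letters $q$ and $q'$ denote powers of $p$, including
$1$. For $m\in\rr^s$ we put $|m|=m_1+\cdots+m_s$.

\subsection{Tight closure}

Let $A$ be a Noetherian domain of characteristic $p$. We write $I^{[q]}$ for
the ideal generated by the $q^{th}$ powers of the elements of $I$. Then
$f\in I^*$ if there is $c\neq 0$ with $cf^q\in I^{[q]}$ for all $q\gg 1$. A
\textit{test element} is a nonzero $c$ such that $cf^q\in I^{[q]}$ for all $q$,
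all $I$, and all $f\in I^*$. It is \textit{completely stable} if it remains a
test element in the localizations of $A$ and their completions.

\begin{thm}\label{tcfacts}
Let $A$ be a domain that is finitely generated over $\Fp$.
\begin{enumerate}
\item[(a)] \cite[Theorem 6.1]{HH94sm} If $c\neq 0$ and $A_c$ is regular, then
a power of $c$ is a completely stable test element.
\item[(b)] \cite[Theorem 3.4]{HH02} Every nonzero element of the Jacobian ideal
of $A$ over $\Fp$ is a test element.
\item[(c)] \cite[Corollary 5.23]{HH94} If $A'$ is a module-finite extension
domain of $A$, then $(IA')^*\cap A=I^*$.
\item[(d)] \cite[Theorem 4.4]{HH90} If $A$ is regular, then $I^*=I$ for all $I$.
\end{enumerate}
\end{thm}

We need two elementary consequences.

\begin{lemma}\label{kunneth}
Let $A_1$ and $A_2$ be geometrically integral, finitely generated
$\Fp$-algebras, and let $A=A_1\otimes A_2$. Let $f_i\in A_i$, let $J_i$ be an
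ideal of $A_i$, and put $J=J_1A+J_2A$. Then $f_1\otimes f_2\in J^*$ if and only
if $f_1\in J_1^*$ or $f_2\in J_2^*$.
\end{lemma}
\begin{proof}
The ``if'' direction is clear. Suppose that $f_i\notin J_i^*$ for $i=1,2$.
The product of smooth algebras is smooth, so Theorem~\ref{tcfacts}(a) gives $A$ a
test element of the form $c_1\otimes c_2$. Since
$A/J^{[q]}=(A_1/J_1^{[q]})\otimes(A_2/J_2^{[q]})$, it is enough to show that
$c_if_i^q\notin J_i^{[q]}$ for all $q\gg1$.

Choose an $A_i$-linear map $\phi:A_i^{1/p}\ra A_i$ with $d:=\phi(1)\neq 0$. If
$c_id^2f_i^{pq}\in J_i^{[pq]}$, then $(c_idf_i^q)^p\in J_i^{[pq]}$. Taking
$p^{th}$ roots and applying $\phi$ gives $c_id^2f_i^q\in J_i^{[q]}$. Hence, if
$c_if_i^q\in J_i^{[q]}$ for infinitely many $q$, then $c_id^2f_i^q\in J_i^{[q]}$ for
all $q$. This contradicts $f_i\notin J_i^*$.
\end{proof}

\begin{lemma}\label{primary}
Let $A$ be a Noetherian $\nn$-graded domain of characteristic $p$, let $I$ be a
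homogeneous ideal, and let $f\in A_\delta$. Then $f\in I^*$ if and only if
$f\in(I+A_{>\delta})^*$.
\end{lemma}
\begin{proof}
Suppose that $c\neq0$ and $cf^q\in(I+A_{>\delta})^{[q]}$ for $q\gg 1$. We may
replace $c$ by a nonzero homogeneous component. For $q>\deg c$, the degree of
$cf^q$ is less than $(\delta+1)q$, and so $cf^q\in I^{[q]}$. The converse is clear.
\end{proof}

\subsection{Seeds}

An algebra over a Noetherian local ring is \textit{big Cohen-Macaulay} if some
system of parameters is a regular sequence on it, and \textit{balanced} if
all of them are. A \textit{seed} is an algebra that maps to a big Cohen-Macaulay
algebra.

\begin{thm}\label{seedfacts}
Let $A$ be a complete local domain of positive characteristic.
\begin{enumerate}
\item[(a)] \cite[Theorem 11.1]{Ho94} We have $f\in I^*$ if and only if $f\in IB$
for some big Cohen-Macaulay $A$-algebra $B$.
\item[(b)] \cite[Theorem 7.8]{D} Every seed over $A$ maps to a balanced big
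Cohen-Macaulay algebra that is an absolutely integrally closed domain.
\end{enumerate}
\end{thm}

Let $A$ be a finitely generated $\nn$-graded domain with $A_0=\Fp$, and let
$\wh A=\prod_n A_n$ be its completion at the irrelevant ideal, which is again a
domain. If $I=(f_1,\ldots,f_r)$ contains a power of the irrelevant ideal, then
$I^{[q]}\wh A\cap A=I^{[q]}$. A completely stable test element now shows that
$f\in I^*$ if and only if $f\in(I\wh A)^*$. By Theorem~\ref{seedfacts}(a),
\begin{equation}\label{forcing}
f\in I^*\iff \wh A[X_1,\ldots,X_r]\big/\big(f-\textstyle\sum_i f_iX_i\big)
\mbox{ is a seed over }\wh A.
\end{equation}

\subsection{Reduction modulo $p$}

From now on $\Lambda=\zz[1/2]$, and $p$ is an odd prime.

\begin{defn}
A $\Lambda$-algebra $A$ is \textit{admissible} if it is flat, finitely
generated, and $\nn$-graded with $A_0=\Lambda$, and all of its fibers are
geometrically integral. A statement holds \textit{modulo $p$} if it holds for the
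images of the data in $A/pA$. For $f\in A$ and an ideal $I$ of $A$, we put
$$
\cP(f,I):=\{p \mbox{ odd}\,|\, f\in I^*\mbox{ modulo }p\}.
$$
\end{defn}

Tensor products of admissible algebras are admissible. An element and an ideal of
$A_\qq=A\otimes\qq$ determine $\cP(f,I)$ up to a finite set, by clearing
denominators. By definition \cite{HH99}, we have $f\in I^*$ in $A_\qq$ when
$\cP(f,I)$ is cofinite.

\subsection{Recursively enumerable sets}

A set is \textit{recursively enumerable} if some algorithm lists its elements. We
fix a standard numbering $W_1,W_2,\ldots$ of the recursively enumerable sets of
positive integers. A set is $\Sigma^0_2$ if it can be defined by a formula
$\exists a\,\forall b\,\Phi$ with $\Phi$ decidable. It is
\textit{$\Sigma^0_2$-complete} if, in addition, every $\Sigma^0_2$ set is its
preimage under some computable map. The set of $\kappa$ for which $W_\kappa$ is finite is
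$\Sigma^0_2$-complete \cite[Chapter IV]{So}.

\begin{thm}[Davis, Putnam, Robinson, Matiyasevich; see \cite{Da}]\label{dprm}
Let $K\subseteq\zz_{>0}^2$ be recursively enumerable. There is a polynomial
$G\in\zz[X_1,\ldots,X_l]$ such that positive integers $a_1,a_2$ satisfy
$(a_1,a_2)\in K$ if and only if
$G(a_1,\ldots,a_l)=0$ for some positive integers $a_3,\ldots,a_l$.
\end{thm}

The easy half of our main theorem is the following observation.

\begin{prop}\label{easy}
If $A$ is admissible, then the set of triples $(p,f,I)$ with $p\notin\cP(f,I)$ is
recursively enumerable.
\end{prop}
\begin{proof}
From a presentation of $A$ and a prime $p$, Gr\"obner bases allow us to compute
a nonzero element $c$ of the Jacobian ideal of $A/pA$. By
Theorem~\ref{tcfacts}(b), $p\notin\cP(f,I)$ if and only if $cf^q\notin I^{[q]}$
modulo $p$ for some $q$. For each $q$ this condition is decidable.
\end{proof}

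\section{Ordinary Powers and Frobenius Powers}\label{powers}

In this section we show that one tight closure membership, defined over
$\Lambda$, can test infinitely many containments in each characteristic. We start
with the pigeonhole principle.

\begin{lemma}\label{pigeon}
Let $\fa$ be an ideal with at most $T$ generators in a ring of characteristic $p$,
and put $\fe=\fa^{T(p-1)}$. Then for all $i\in\nn$ and all $q$,
$$
(\fa^i)^{[q]}\,\fa^{T(q-1)}=\fa^{iq+T(q-1)}
\qquad\mbox{and}\qquad
\fe\,\fe^{[p]}\cdots\fe^{[q/p]}=\fa^{T(q-1)}.
$$
\end{lemma}
\begin{proof}
Take a monomial of degree $iq+T(q-1)$ in the generators. Write its exponent vector
as $\rho+q\lambda$ with all entries of $\rho$ in $[0,q-1]$. Then
$|\rho|\leq T(q-1)$, so $|\lambda|\geq i$. This proves the first equality. The
second follows by induction on $q$, because the first gives
$\fe\,(\fa^{T(q/p-1)})^{[p]}=\fa^{T(q-1)}$.
\end{proof}

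\begin{prop}\label{spread}
Let $A$ be admissible, and let $\fa$ be a homogeneous ideal that is nonzero modulo
every odd prime. There are an integer $T\geq1$, an admissible graded $A$-algebra $R$ with
$R_1\neq0$, and an algorithm that produces from each $j\geq T$ a homogeneous element
$f^{(j)}\in R$, with the following property. For every ideal $J$ of $A$ and every odd
prime $p$, these conditions are equivalent modulo $p$:
\begin{enumerate}
\item[(i)] $f^{(j)}\in(JR)^*$.
\item[(ii)] $\fa^{jq}\subseteq(J^{[q]})^*$ in $A$ for all $q$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $T$ homogeneous generators of $\fa$, and let $b_1,\ldots,b_k$ be the monomials of
degree $2T$ in them. Put
$$
R:=A[t_1,\ldots,t_k,\tau,\tau',g]/(g^2-\beta),\qquad
\beta:=t_1b_1+\cdots+t_kb_k.
$$
Give $\tau$ and $\tau'$ degree one, give $g$ a large degree, and give the $t_i$ the
positive degrees that make the relation homogeneous. Then $R$ is a free $A$-module,
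with a basis consisting of the monomials in the $t_i,\tau,\tau'$ and their products
with $g$. On any geometric fiber some $b_i$ is nonzero. It is a nonzerodivisor on
$R$, and $R_{b_i}$ is a polynomial ring over $A_{b_i}$. Hence $R$ is admissible. By
Theorem~\ref{tcfacts}(a), the same observation shows that $R/pR$ has a test element
that lies in $A/pA$.

Let $h_1,\ldots,h_L$ be the monomials of degree $j-T$ in the generators of $\fa$.
Let $\delta=L+\max_i\deg h_i$, and put
$$
f^{(j)}:=g\sum_{i=1}^L\tau^i(\tau')^{\delta-i-\deg h_i}h_i.
$$

We now work modulo $p$. For $q=p^e$ we have
$$
g^q=g\,\beta^{(q-1)/2}=g\prod_{i=0}^{e-1}\big(\beta^{(p-1)/2}\big)^{p^i}.
$$
The multinomial coefficients in $\beta^{(p-1)/2}$ are nonzero, so the coefficients of
this polynomial in the $t$'s generate $\fe=\fa^{T(p-1)}$. Its exponents are less than
$p$. By uniqueness of base $p$ expansions, no two terms combine when the product is
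expanded. Thus the coefficients of $\beta^{(q-1)/2}$ generate
$\fe\,\fe^{[p]}\cdots\fe^{[q/p]}$. By Lemma~\ref{pigeon}, the coefficients of
$(f^{(j)})^q$ in our basis generate
$(\fa^{j-T})^{[q]}\fa^{T(q-1)}=\fa^{jq-T}$. Therefore, for $c\in A$,
\begin{equation}\label{coeff}
c\,(f^{(j)})^q\in J^{[q]}R\iff c\,\fa^{jq-T}\subseteq J^{[q]}.
\end{equation}

Assume (i), and let $c\in A$ be a test element of $R$. If $h\in\fa^{jq}$, then
$h^{q'}\in\fa^{jqq'}$. By \eqref{coeff}, $ch^{q'}\in J^{[qq']}$ for all $q'$, which
proves (ii). Conversely, assume (ii). Let $c$ be the product of a test element of $A$
and a nonzero element of $\fa^T$. Then the right side of \eqref{coeff} holds for all
$q$, which proves (i).
\end{proof}

\section{Definition and Properties of Detectors}

When $\fa$ is a sum of ideals $\fa_0,\ldots,\fa_s$, condition (ii) above splits into one
containment for each monomial in the $\fa_i$. We will choose the $\fa_i$ so that we can
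tell which of these containments fail.

\begin{defn}
A \textit{detector} in $s$ variables consists of an admissible algebra $A$, homogeneous
ideals $\fa_0,\ldots,\fa_s$ that are nonzero modulo every odd prime, and a finite list
$\sigma$ of homogeneous elements of positive degree. For $m\in\nn^s$ and a positive
integer $n\geq|m|$, put
$$
\fc(n,m):=\fa_0^{n-|m|}\fa_1^{m_1}\cdots\fa_s^{m_s},
$$
and let $J_n$ be generated by the $n^{th}$ powers of the members of $\sigma$.
\begin{enumerate}
\item[(a)] The detector \textit{kills} $m$ at $p$ if $\fc(n,m)\subseteq J_n^*$ modulo $p$
for every such $n$.
\item[(b)] It \textit{detects} $m$ at $p$ if, for every such $n$, we have
$\fc(qn,qm)\not\subseteq J_{qn}^*$ modulo $p$ for all $q\gg1$.
\end{enumerate}
\end{defn}

Note that $J_n^{[q]}=J_{qn}$ modulo $p$. We can add a variable to a detector by setting
the new $\fa_i$ equal to $\fa_0$. The new coordinate then has no effect on which vectors
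are killed or detected.

The \textit{product} of two detectors in $s$ variables has ring $A'\otimes_\Lambda A''$ and
ideals $\fa_i'\fa_i''$, and its list is the union of the two lists.

\begin{lemma}\label{product}
The product kills $m$ at $p$ if either factor does. It detects $m$ at $p$ if both
factors do.
\end{lemma}
\begin{proof}
We have $\fc(n,m)=\fc'(n,m)\fc''(n,m)$, and $J_n$ is generated by $J_n'$ and $J_n''$.
Apply Lemma~\ref{kunneth}.
\end{proof}

\begin{lemma}\label{linear}
Let $\ell(m)=\ell_1m_1+\cdots+\ell_sm_s$ with $\ell_i\in\zz$. There is a detector that, at
every odd prime, detects $m$ if $\ell(m)<0$ and kills $m$ otherwise.
\end{lemma}
\begin{proof}
Choose an integer $k$ larger than every $|\ell_i|$. Take $A=\Lambda[t]$, $\fa_0=(t^k)$,
$\fa_i=(t^{k+\ell_i})$, and $\sigma=t^k$. Then $\fc(n,m)=(t^{kn+\ell(m)})$, while
$J_n^*=J_n=(t^{kn})$ modulo $p$.
\end{proof}

\section{Quadratic Detectors}

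Let $E$ be the elliptic curve $y^2=x^3-x$ over $\Lambda$, and let $Y=E\times_\Lambda E$. Let
$F_1,F_2,F_3$ be the preimages of the zero section under the two projections and the
difference map $Y\ra E$. We identify $v\in\zz^3$ with the divisor $v_1F_1+v_2F_2+v_3F_3$,
and we write $\cO(v)$ for its line bundle.

On each fiber, $F_i^2=0$ and $F_i\cdot F_j=1$ for $i\neq j$. So the Euler characteristic of
$\cO(v)$ is
$$
\chi(v)=v_1v_2+v_1v_3+v_2v_3.
$$
We use the standard facts about abelian surfaces \cite[Section 16]{Mu}. The canonical bundle
is trivial, and effective divisors are nef. If $\chi(v)>0$, then $v$ or $-v$ is ample. If
$\chi(v)\neq0$, then $\cO(v)$ has just one nonzero cohomology group, of dimension
$|\chi(v)|$. This group is $H^0$ if $v$ is ample, $H^1$ if $\chi(v)<0$, and $H^2$ if $-v$
is ample. In particular, $v\in\nn^3$ is ample if at least two of its coordinates are positive.

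The bundle $\cO(2F_i)$ is generated by two sections pulled back from $E$. Hence $\cO(v)$ is
globally generated if $v\in2\nn^3$, and the ring
$$
C:=\bigoplus_{v\in\nn^3}C_v,\qquad C_v:=H^0(Y,\cO(v)),
$$
is finitely generated, by Zariski's theorem on semiample line bundles. For each
$v\in\nn^3$, the number $h^0(\cO(v))$ is the same on all fibers: it is $\chi(v)$, or the only
nonzero coordinate of $v$, or $1$. So the formation of $C$ commutes with base change, and $C$
is admissible when graded by $|v|$.

\begin{lemma}\label{surface}
The following statements hold modulo every odd prime.
\begin{enumerate}
\item[(a)] If $L\in2\nn^3$ and $v-2L$ has positive coordinates, then $C_vC_L=C_{v+L}$.
\item[(b)] The ring $C$ has a test element in $C_{(k,k,k)}$ for some $k\geq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) This is Castelnuovo's lemma. Since $V=C_L$ generates $\cO(L)$, the Koszul complex
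$$
\cdots\ra\textstyle\bigwedge^3V\otimes\cO(v-2L)\ra\bigwedge^2V\otimes\cO(v-L)\ra
V\otimes\cO(v)\ra\cO(v+L)\ra0
$$
is exact. As $H^1(\cO(v-L))=H^2(\cO(v-2L))=0$, the last map onto $\cO(v+L)$ is surjective
on global sections.

(b) Let $c\in C_{(1,1,1)}$ be nonzero. The open set $Y_c$ where $c\neq0$ is affine, and the
localization of $C$ at $c$ is $\bigoplus_{v\in\zz^3}H^0(Y_c,\cO(v))$. This is the coordinate
ring of a $\mathbb{G}_m^3$-torsor over $Y_c$, so it is regular. Apply
Theorem~\ref{tcfacts}(a).
\end{proof}

\begin{prop}\label{conic}
For each of the two inequalities $m_1m_2<m_3^2$ and $m_1m_2>m_3^2$, there is a detector in
three variables that, at every odd prime, detects $m$ if the inequality holds and kills $m$
otherwise.
\end{prop}
\begin{proof}
Put $M(m)=(m_1+m_3,\,m_2+m_3,\,-m_3)$. Then
$$
\chi(M(m))=m_1m_2-m_3^2\qquad\mbox{and}\qquad M(m)\cdot(F_1+F_2)=m_1+m_2.
$$
For $m\in\nn^3$, it follows that $M(m)$ is ample if and only if $m_1m_2>m_3^2$. By passing
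to a limit, it is nef if $m_1m_2\geq m_3^2$.

We call the first inequality case $r=1$ and the second case $r=2$. Define divisors as follows.
$$
\begin{array}{c|c|c|c|c|c|c}
r & H & N(m) & L_0 & L_1 & L_2 & L_3\\ \hline
1 & (0,0,2) & 2M(m) & (0,0,4) & (2,0,4) & (0,2,4) & (2,2,2)\\
2 & (2,2,0) & -2M(m) & (6,6,0) & (4,6,0) & (6,4,0) & (4,4,2)
\end{array}
$$
In both cases $L_0=(r+1)H$ and $L_i=L_0+N(e_i)$, where the $e_i$ are the standard basis vectors.

There are $r+1$ sections $\sigma_0,\ldots,\sigma_r\in C_H$ without common zeros. For $r=1$,
take the two sections that generate $\cO(2F_3)$. For $r=2$, let $\alpha_0,\alpha_1$ generate
$\cO(2F_1)$, let $\beta_0,\beta_1$ generate $\cO(2F_2)$, and take
$\alpha_0\beta_0$, $\alpha_0\beta_1+\alpha_1\beta_0$, $\alpha_1\beta_1$. Our detector has ring
$C$, list $\sigma_0,\ldots,\sigma_r$, and ideals $\fa_i$ generated by $C_{L_i}$.

Work modulo $p$. Fix $m$ and $n\geq|m|$, and write $N=N(m)$. The ideal $\fc(n,m)$ is generated
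in degree $D:=N+(r+1)nH$. The table shows that $N+nH\in\nn^3$. Let $B\in\nn^3$ have positive
coordinates. The Koszul complex on $\sigma_0^{qn},\ldots,\sigma_r^{qn}$ gives an exact sequence
$$
0\ra\cO(qN+B)\ra K_r\ra\cdots\ra K_1\ra\cO(qD+B)\ra0,
$$
in which $K_i$ is a direct sum of copies of $\cO(qN+(r+1-i)qnH+B)$. For $1\leq i\leq r$ these
divisors have positive coordinates. So the $K_i$ have no higher cohomology, and their sections
lie in $C$. The connecting maps therefore give an isomorphism
\begin{equation}\label{koszul}
(C/J_{qn})_{qD+B}\cong H^r(Y,\cO(qN+B)).
\end{equation}
As $B$ varies, these isomorphisms commute with multiplication by homogeneous elements of $C$.

Suppose first that the inequality fails. We claim that the right side of \eqref{koszul} vanishes
for all $q$. If $r=1$, then $N$ is nef, and so $qN+B$ is ample. If $r=2$, then $-N$ is not ample.
Hence $-qN-B$ is not effective, and the claim follows from Serre duality. Thus, if $c\in C_B$ is
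nonzero, then $cf^q\in J_{qn}$ for all $f\in C_D$ and all $q$. The detector kills $m$.

Suppose now that the inequality holds. Then $\chi(N)<0$ if $r=1$, and $-N$ is ample if $r=2$.
Choose $B$ so that each $B-2L_i$ has positive coordinates. For $q\gg1$,
\begin{equation}\label{growth}
\dim H^r(Y,\cO(qN+B))=|\chi(qN+B)|=|\chi(N)|q^2+O(q).
\end{equation}
Let $c\in C_{B'}$ be a test element as in Lemma~\ref{surface}(b), and let $Z$ be its divisor.
Repeated use of Lemma~\ref{surface}(a) gives $C_{qD+B}\subseteq\fc(qn,qm)$. If
$\fc(qn,qm)\subseteq J_{qn}^*$, then $cC_{qD+B}\subseteq J_{qn}$. By \eqref{koszul}, the map
$$
c:H^r(Y,\cO(qN+B))\ra H^r(Y,\cO(qN+B+B'))
$$
is then zero. But its kernel is a quotient of $H^{r-1}(Z,\cO(qN+B+B')|_Z)$, which has dimension
$O(q)$ because $Z$ is a fixed curve. By \eqref{growth}, this is impossible for $q\gg1$. The
detector detects $m$.
\end{proof}

\section{Detecting Powers of the Characteristic}

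The detectors constructed so far behave in the same way at all primes. We now construct one that
does not. For $y\in\nn$, let $P(y)$ be the least power of $p$ that is greater than $y$.

\begin{lemma}\label{pade}
Let $x,y,z\in\nn$ with $y\geq3z$. Suppose that $U,V\in\Fp[Z]$ have degree less than $z$, that
$U\neq0$, and that
$$
(1+Z)^xU\equiv V\pmod{Z^{y+z}}.
$$
Then $|x-x'|<z$ for some multiple $x'$ of $P(y)$.
\end{lemma}
\begin{proof}
The polynomials $U$ and $V$ have the same order at $Z=0$, and this order is less than $z$. Write
$V/U=(1+Z)^iW$, where the rational function $W$ has no zero or pole at $Z=-1$. Then $|i|<z$ and
$\deg W<z$. Here the degree is the larger of the degrees of the numerator and denominator in lowest
terms. With $x'=x-i$, we have
$$
(1+Z)^{x'}\equiv W\pmod{Z^{y+1}}.
$$

Suppose that $W$ is not constant. Let $q$ be the largest power of $p$ such that $q$ divides $x'$
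and $W$ is a $q^{th}$ power. Write $x'=qx_0$ and $W=W_0^q$. Write $W_0=V_0/U_0$ in lowest terms, and
let $d=\deg W_0\geq1$. The function $(1+Z)^{x_0}/W_0-1$ vanishes at $0$ to order at least
$(y+1)/q$. Taking the logarithmic derivative of $(1+Z)^{x_0}/W_0$, we see that
$$
\frac{x_0}{1+Z}-\frac{W_0'}{W_0}=\frac{x_0U_0V_0-(1+Z)(V_0'U_0-V_0U_0')}{(1+Z)U_0V_0}
$$
vanishes at $0$ to order at least $(y+1)/q-1$.

This function is not zero. Indeed, $W_0'/W_0$ is regular at $-1$, so its vanishing would force both
$p\,|\,x_0$ and $W_0'=0$, contrary to the choice of $q$. Its numerator has degree at most $2d$.
Therefore
$$
y+1\leq q(2d+1)\leq 3\deg W<3z,
$$
which is a contradiction.

So $W$ is constant, and $(1+Z)^{x'}\equiv1\pmod{Z^{y+1}}$. If $x'\neq0$, then the order of
$(1+Z)^{x'}-1$ at $0$ is the largest power of $p$ dividing $x'$. That power exceeds $y$, and so
$P(y)$ divides $x'$.
\end{proof}

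\begin{prop}\label{integral}
There is a detector in three variables with the following properties at every odd prime $p$.
\begin{enumerate}
\item[(a)] It kills $(x,y,z)$ if $y\geq3z$ and no multiple $x'$ of $P(y)$ has $|x-x'|<z$.
\item[(b)] It detects $(x,y,z)$ if $z\geq1$, the sum $y+z$ is a power of $p$, and $x$ is a positive
multiple of $y+z$.
\end{enumerate}
\end{prop}
\begin{proof}
Let
$$
A=\Lambda[\sigma_1,\sigma_2,\sigma_3,\rho_1,\rho_2,\rho_3]/(\sigma_1\rho_1-\sigma_2\rho_2-\sigma_3\rho_3),
$$
with its standard grading and the list $\sigma_1,\sigma_2,\sigma_3$. Put $X_i=\sigma_i\rho_i$, so that
$X_3=X_1-X_2$. Put $\fn=(X_1,X_2)$ and
$$
\fa_0=(\sigma_1\sigma_2\sigma_3),\qquad \fa_1=\sigma_3\fn,\qquad
\fa_2=\sigma_1\sigma_2\fn,\qquad \fa_3=(\sigma_1\sigma_2).
$$
For $m=(x,y,z)$ we then have $\fc(n,m)=\sigma^a\fn^{x+y}$, where $a=(n-x,\,n-x,\,n-y-z)$.

Work modulo $p$. Give $A$ the $\zz^3$-grading in which $\sigma_i$ has degree $e_i$ and $\rho_i$ has
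degree $-e_i$. The part of degree zero is the polynomial ring $Q=\Fp[X_1,X_2]$, and the part of degree
$a$ is $\sigma^aQ$. The part of $\sigma_i^nA$ of degree $a$ is $\sigma^aX_i^{n-a_i}Q$. So for $h\in Q$,
\begin{equation}\label{twovar}
\sigma^ah\in J_n\iff h\in(X_1^x,X_2^x,X_3^{y+z})Q.
\end{equation}
We study forms in $Q$ by setting $X_2=1$, $X_3=Z$, and $X_1=1+Z$. Forms of degree $d$ become
polynomials in $Z$ of degree at most $d$. Let $\Gamma=\Fp[Z]/(Z^{y+z})$, and let $\Gamma_{\leq d}$ be
the image in $\Gamma$ of these polynomials. For $k\geq0$, a form of degree $x+y+k$ lies in the ideal
in \eqref{twovar} exactly when its image in $\Gamma$ lies in
$\Gamma_{\leq y+k}+(1+Z)^x\Gamma_{\leq y+k}$.

(a) Suppose that $y\geq3z$ and $\fc(n,m)\not\subseteq J_n$. Then
$\Gamma_{\leq y}+(1+Z)^x\Gamma_{\leq y}\neq\Gamma$. The coefficient of $Z^{y+z-1}$ in a product is a
perfect pairing on $\Gamma$, and the orthogonal complement of $\Gamma_{\leq y}$ is
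$\Gamma_{\leq z-2}$. Hence there is a nonzero $U\in\Gamma_{\leq z-2}$ with
$(1+Z)^xU\in\Gamma_{\leq z-2}$. By Lemma~\ref{pade}, some multiple $x'$ of $P(y)$ has $|x-x'|<z$.

(b) The ring $A_{X_2}$ is regular, so some power $X_2^k$ is a test element. The hypothesis of (b) is
preserved when $m$ is multiplied by $q$. It is therefore enough to show that
$X_2^k\fc(n,m)\not\subseteq J_n$ when $z>k+1$. Since $x+y\geq y+z$, the forms of degree $x+y+k$ in
$X_2^k\fn^{x+y}$ map onto $\Gamma$. On the other hand, $(1+Z)^x=1$ in $\Gamma$. So the forms of that
degree in the ideal of \eqref{twovar} map into $\Gamma_{\leq y+k}$, which is a proper subspace.
\end{proof}

\section{Arbitrary Sets of Primes}

We now combine the three kinds of detectors. Call an inequality \textit{elementary} if it has one of
the forms
$$
\ell(m)<0,\qquad m_am_b<m_c^2,\qquad m_am_b>m_c^2,
$$
where $\ell$ is a linear form with integer coefficients and the indices $a,b,c$ are distinct.

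\begin{lemma}\label{normalform}
Let $\cU\subseteq\rr_{>0}^t$ be defined by finitely many inequalities $G'(\lambda)<G''(\lambda)$, where in
each one $G'$ and $G''$ are forms of the same positive degree with integer coefficients. Then there is a
set $\Omega\subseteq\rr^s_{>0}$, with $s\geq t$, defined by finitely many elementary inequalities, such
that:
\begin{enumerate}
\item[(a)] The projection onto the first $t$ coordinates maps $\Omega$ into $\cU$.
\item[(b)] A point of $\cU$ whose coordinates are at most $\rho$ is the image of a point $m\in\Omega$ with
$|m|\leq2s\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
After moving terms, we may assume that all coefficients are nonnegative. Introduce a variable $w$, and two
variables $\mu^-$ and $\mu^+$ for each monomial $\mu$ in $\lambda$ of positive degree up to the largest
degree that occurs. Require all variables to be positive. If $\mu=\lambda_i$, impose
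$\mu^-<\lambda_i<\mu^+$. If $\deg\mu>1$, fix a factorization $\mu=\lambda_i\nu$ and impose
$$
w\mu^-<\lambda_i\nu^-\qquad\mbox{and}\qquad\lambda_i\nu^+<w\mu^+.
$$
An inequality $ab<cd$ of this kind is expressed by the elementary inequalities $ab<e^2<cd$, with a new
variable $e$. By induction, these conditions imply that
$$
\mu^-<\mu(\lambda)/w^{\deg\mu-1}<\mu^+.
$$
Finally, for each inequality $G'<G''$, impose the linear inequality obtained by replacing each monomial
$\mu$ of $G'$ with $\mu^+$ and each monomial $\mu$ of $G''$ with $\mu^-$. This proves (a).

For (b), take $w=\rho$ and $\mu^\pm=(1\pm\varepsilon)^{\deg\mu}\mu(\lambda)/w^{\deg\mu-1}$, and choose each
$e$ in the required interval. For small $\varepsilon>0$, all of the inequalities hold and all coordinates are
at most $2\rho$.
\end{proof}

Let $K$ be the set of pairs $(\kappa,p)$ such that $p$ is an odd prime and $p\in W_\kappa$. This set is
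recursively enumerable.

\begin{prop}\label{universal}
There is a detector, in some number $s\geq2$ of variables, with the following properties for every integer
$\kappa\geq1$ and every odd prime $p$. Say that a pair $(m,q)$, with $m\in\nn^s$, is in the \emph{window} of
$\kappa$ if
$$
4\kappa<m_1/q<4\kappa+1\qquad\mbox{and}\qquad 4\kappa^2<m_2/q<4\kappa^2+1.
$$
\begin{enumerate}
\item[(a)] If $(\kappa,p)\notin K$, then $m$ is killed at $p$ whenever $(m,q)$ is in the window of $\kappa$.
\item[(b)] If $(\kappa,p)\in K$, then there is a pair $(m,q)$ in the window of $\kappa$ such that
$|m|\leq 11s\kappa^2q$ and $m$ is detected at $p$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $G\in\zz[X_1,\ldots,X_l]$ be given by Theorem~\ref{dprm} for $K$, and let $d\geq1$ be at least its
degree. For $\xi\in\rr^l_{>0}$, put $\omega=1+\xi_1+\cdots+\xi_l$. By the mean value theorem there is an
integer $\gamma\geq1$ such that
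\begin{equation}\label{mvt}
|G(\xi)-G(a)|\leq\gamma\,\omega^{d-1}\|\xi-a\|_\infty\quad\mbox{whenever }\|\xi-a\|_\infty\leq1.
\end{equation}

We use positive variables $u,v,y,y',z,x_0,x_1,\ldots,x_l$, in this order, and put $\xi_i=x_i/y$ for
$1\leq i\leq l$. Let $\cU$ be defined by
\begin{gather}
y<x_0<y+2z,\qquad y'<x_2<y'+2z,\label{u1}\\
16\gamma\,\omega^dz<y,\qquad 3z<y',\label{u2}\\
\xi_i>1/2\mbox{ for all }i,\qquad |G(\xi)|<1/2,\qquad|\xi_1-v/u|<1/4.\label{u3}
\end{gather}
Once denominators are cleared, Lemma~\ref{normalform} applies and gives a set $\Omega\subseteq\rr^s_{>0}$. For
each elementary inequality defining $\Omega$, including the positivity of the coordinates, take the detector of
Lemma~\ref{linear} or Proposition~\ref{conic}. Take also a copy of the detector of
Proposition~\ref{integral} for each of the triples
\begin{equation}\label{triples}
(x_0,y,z),\ (x_1,y,z),\ \ldots,\ (x_l,y,z),\quad\mbox{and}\quad(x_2,y',z).
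\end{equation}
Our detector is the product of all of these. Note that $m_1=u$ and $m_2=v$, and that $|v/u-\kappa|<1/4$ in the
window of $\kappa$.

(a) Suppose that $(m,q)$ is in the window of $\kappa$ and that $m$ is not killed at $p$. We show that
$(\kappa,p)\in K$. By Lemma~\ref{product}, no factor kills $m$. Hence $m\in\Omega$, and
\eqref{u1}--\eqref{u3} hold. In particular, $y>16z$ and $y'>3z$. Put $P=P(y)$ and $P'=P(y')$. By
Proposition~\ref{integral}(a), there are integers $a_0,\ldots,a_l$ with
$$
|x_i-a_iP|<z.
$$
Since $a_0P>y-z>0$, we have $P\leq a_0P<x_0+z$. The last triple in \eqref{triples} gives $P'<x_2+z$ in the
same way. By \eqref{u1},
\begin{equation}\label{near}
y<P<y+3z\qquad\mbox{and}\qquad y'<P'<y'+3z.
\end{equation}

Let $1\leq i\leq l$. As $z<y<P$, we have $0\leq a_i<\xi_i+1$. Therefore, by \eqref{near} and \eqref{u2},
$$
|\xi_i-a_i|\leq\frac{|x_i-a_iP|+a_i(P-y)}{y}<\frac{z}{y}(4+3\xi_i)\leq\frac{4\omega z}{y}
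<\frac{1}{4\gamma\,\omega^{d-1}}\leq\frac14.
$$
Put $a=(a_1,\ldots,a_l)$. By \eqref{mvt} and \eqref{u3}, the $a_i$ are positive, $|G(a)|<3/4$, and
$|a_1-\kappa|<3/4$. These quantities are integers, so $G(a)=0$ and $a_1=\kappa$. Thus $(\kappa,a_2)\in K$, and in
particular $a_2$ is a prime.

It remains to see that $a_2=p$. By \eqref{u1} and \eqref{near}, $|x_2-P'|<3z$. Hence
$$
|a_2P-P'|<4z<P.
$$
Since $a_2\geq2$, this forces $P'>P$. Then $P$ divides $P'$, and so $a_2P=P'$. The prime $a_2$ is thus a power
of $p$, which means that $a_2=p$.

(b) Choose positive integers $a_1=\kappa$, $a_2=p$, $a_3,\ldots,a_l$ with $G(a)=0$. Choose
$u,v\in\zz[1/p]$ with $4\kappa<u<4\kappa+1$ and $4\kappa^2<v<4\kappa^2+1$. For a positive
$\varepsilon\in\zz[1/p]$ and a number $P=p^{-e}$, put
$$
z=\varepsilon P,\quad y=P-z,\quad y'=pP-z,\quad x_0=P,\quad x_i=a_iP\ \ (1\leq i\leq l).
$$
Then $\xi_i=a_i/(1-\varepsilon)$. For small $\varepsilon$, conditions \eqref{u1}--\eqref{u3} hold, whatever the
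value of $e$. For large $e$, all of these coordinates are at most $5\kappa^2$.

By Lemma~\ref{normalform}(b), this point lifts to a point of $\Omega$ with coordinate sum at most $10s\kappa^2$.
Since $\Omega$ is open, we can move the added coordinates into $\zz[1/p]$ while keeping the sum below
$11s\kappa^2$. Multiply the point by a power $q$ of $p$ that clears all denominators. The resulting vector $m$ lies
in $\Omega$, because $\Omega$ is a cone, and $(m,q)$ is in the window of $\kappa$. Each triple in \eqref{triples}
satisfies the hypothesis of Proposition~\ref{integral}(b). So every factor detects $m$ at $p$, and
Lemma~\ref{product} finishes the proof.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
There are an admissible $\zz[1/2]$-algebra $R$ and an algorithm that produces, from each $\kappa\geq1$, a
homogeneous element $f_\kappa\in R$ and a homogeneous ideal $I_\kappa$ containing a power of $R_{>0}$, such that
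$$
\cP(f_\kappa,I_\kappa)=\{p\mbox{ an odd prime}\,|\,p\notin W_\kappa\}.
$$
Consequently, a set of odd primes has the form $\cP(f,I)$, for an element $f$ and an ideal $I$ of $R$, if and only
if its complement in the set of odd primes is recursively enumerable.
\end{thm}
\begin{proof}
Let $(A;\fa_0,\ldots,\fa_s;\sigma)$ be the detector of Proposition~\ref{universal}. We adjoin four variables whose
purpose is to select a window. Put $A'=A[\zeta_1,\zeta_2,\eta_1,\eta_2]$, with the new variables in degree one, and
$$
\fa:=\zeta_1\eta_2\fa_1A'+\eta_1\zeta_2\fa_2A'+\sum_{i\neq1,2}\eta_1\eta_2\fa_iA'.
$$
Then, for every $n\geq1$,
\begin{equation}\label{expand}
\fa^n=\sum_{|m|\leq n}\zeta_1^{m_1}\eta_1^{n-m_1}\zeta_2^{m_2}\eta_2^{n-m_2}\,\fc(n,m)A'.
\end{equation}
Apply Proposition~\ref{spread} to $A'$ and $\fa$, and let $R$ and $T$ be the result. None of these choices depends
on $\kappa$ or $p$.

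Given $\kappa$, put $j=11s\kappa^2+T$ and
$$
J:=J_jA'+\big(\zeta_1^{4\kappa+1},\ \eta_1^{j-4\kappa},\ \zeta_2^{4\kappa^2+1},\ \eta_2^{j-4\kappa^2}\big).
$$
Work modulo $p$, and take $n=jq$ in \eqref{expand}. The monomial in the summand for $m$ lies outside the
$q^{th}$ Frobenius power of the monomial ideal just displayed if and only if $(m,q)$ is in the window of $\kappa$.
That ideal is tightly closed in the polynomial ring on the four new variables. By Lemma~\ref{kunneth}, the summand
for $m$ fails to lie in $(J^{[q]})^*$ exactly when
$$
(m,q)\mbox{ is in the window of }\kappa\qquad\mbox{and}\qquad\fc(jq,m)\not\subseteq J_{jq}^*.
$$
If $p\notin W_\kappa$, then Proposition~\ref{universal}(a) shows that this never happens. If $p\in W_\kappa$, take
$(m,q)$ as in Proposition~\ref{universal}(b). Then $|m|\leq jq$, and it happens for the pair $(q'm,q'q)$ when
$q'\gg1$. Thus $\fa^{jq}\subseteq(J^{[q]})^*$ for all $q$ if and only if $p\notin W_\kappa$.

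By Proposition~\ref{spread}, $f^{(j)}\in(JR)^*$ modulo $p$ if and only if $p\notin W_\kappa$. Put $f_\kappa=f^{(j)}$,
let $\delta$ be its degree, and put $I_\kappa=JR+R_{>\delta}$. Generators of $I_\kappa$ can be written down from a
fixed set of homogeneous generators of $R$. The first assertion now follows from Lemma~\ref{primary}, and the second
from the first together with Proposition~\ref{easy}.
\end{proof}

\begin{cor}\label{hyper}
There is a graded hypersurface $R'=\zz[1/N][Y_0,\ldots,Y_d]/(F)$, for some even integer $N$ and some positive weights
on the variables, for which Theorem~\ref{main} holds at all primes not dividing $N$.
\end{cor}
\begin{proof}
Extend a nonzero element $y_1$ of degree one to a homogeneous system of parameters $y_1,\ldots,y_d$ of $R_\qq$. The
fraction field of $R_\qq$ is generated by $y_1$ and the subfield of homogeneous fractions of degree zero. This subfield
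is finite over the corresponding subfield for $\qq[y_1,\ldots,y_d]$. Choose a primitive element and clear its
denominator. We obtain a homogeneous $y_0\in R_\qq$ of positive degree such that the hypersurface
$\qq[y_0,\ldots,y_d]$ has the same fraction field as $R_\qq$. Let $c$ be a nonzero homogeneous element of the conductor.

For a suitable $N$, the ring $R'=\zz[1/N][y_0,\ldots,y_d]$ is a hypersurface, $R[1/N]$ is module-finite over it, and
$cR\subseteq R'$. By generic freeness, we may also assume that $R'/pR'\ra R/pR$ is injective and that $c$ is nonzero
modulo $p$ for all $p\nmid N$. If $I=(f_1,\ldots,f_r)$, then modulo such a prime $f\in I^*$ if and only if
$cf\in(cI)^*$. By Theorem~\ref{tcfacts}(c), this holds if and only if $cf\in((cf_1,\ldots,cf_r)R')^*$. Now apply
Lemma~\ref{primary} in $R'/pR'$.
\end{proof}

\begin{cor}\label{seedprimes}
Let $S$ be a set of odd primes with recursively enumerable complement. There is a finitely generated $R$-algebra $Q$ such
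that, for every odd prime $p$, the algebra $Q\otimes_R\wh{R/pR}$ is a seed over $\wh{R/pR}$ if and only if $p\in S$.
\end{cor}
\begin{proof}
Write $S=\cP(f_\kappa,I_\kappa)$ with $I_\kappa=(f_1,\ldots,f_r)$. Take
$Q=R[X_1,\ldots,X_r]/(f_\kappa-\sum_if_iX_i)$ and use \eqref{forcing}.
\end{proof}

\begin{exam}\label{twin}
(1) Take alternate blocks of consecutive odd primes, with block lengths that grow quickly and computably. Their union is
a decidable set, and so it has the form $\cP(f,I)$. It has lower density $0$ and upper density $1$ in the primes.

(2) The set of odd primes $p$ for which $p+2$ is composite has the form $\cP(f,I)$. For this pair, $f\in I^*$ in
characteristic zero if and only if there are only finitely many twin primes.
\end{exam}

\section{Seeds and Tight Closure in Characteristic Zero}

In this section $R$ is the ring of Theorem~\ref{main}, and $\fm$ is the irrelevant ideal of $R_\qq$. A \textit{pair} will
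mean a homogeneous element $f\in R_\qq$ together with a homogeneous $\fm$-primary ideal $I$, given by generators.

\begin{defn}
A set $\cT$ of pairs is a \textit{version of tight closure} if it contains every pair for which $\cP(f,I)$ is cofinite and
no pair for which $\cP(f,I)$ is finite.
\end{defn}

The smallest version is the closure of Hochster and Huneke. The largest asks for infinitely many primes. Others ask that
$\cP(f,I)$ have density one, or that it belong to a fixed nonprincipal ultrafilter, as in \cite{S03}.

\begin{thm}\label{complexity}
The set of pairs with $f\in I^*$ in $R_\qq$ is $\Sigma^0_2$-complete. Moreover, no version of tight closure is recursively
enumerable, and none has recursively enumerable complement.
\end{thm}
\begin{proof}
We have $f\in I^*$ if and only if there is a bound beyond which every prime lies in $\cP(f,I)$. By Proposition~\ref{easy},
this is a $\Sigma^0_2$ condition. Let $p_i$ be the $i^{th}$ odd prime. From $\kappa$ we can compute an index $\kappa'$ with
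$W_{\kappa'}=\{p_i\,|\,i\in W_\kappa\}$. By Theorem~\ref{main}, $f_{\kappa'}\in I_{\kappa'}^*$ in $R_\qq$ if and only if
$W_\kappa$ is finite. This proves completeness.

For a Turing machine $M$, let $S_M$ be the set of odd primes $p$ such that $M$ halts on the empty input within $p$ steps.
This set is cofinite if $M$ halts and empty if it does not. Indices for both $S_M$ and its complement can be computed from
$M$. By Theorem~\ref{main}, we can compute one pair with $\cP(f,I)=S_M$, and another for which $\cP(f,I)$ is the complement
of $S_M$. For any version $\cT$, the first pair is in $\cT$ exactly when $M$ halts, and the second exactly when $M$ does not
halt. The set of machines that do not halt is not recursively enumerable, so neither $\cT$ nor its complement is.
\end{proof}

We finally return to big Cohen-Macaulay algebras. Consider the language of rings with a constant for each of finitely many
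generators of $R_\qq$. Call a class $\cC$ of $R_\qq$-algebras \textit{effectively axiomatized} if it is the class of models
of a recursively enumerable set of first-order sentences in this language. For example, one can require in this way that the
elements of $R_\qq$ outside $\fm$ be invertible, that a given system of parameters be a regular sequence, that the algebra be
a domain, or that every nonconstant monic polynomial have a root. In positive characteristic, Theorem~\ref{seedfacts} describes
tight closure by algebras that satisfy conditions of just this kind.

\begin{thm}\label{noclass}
Let $\cC$ be an effectively axiomatized class of $R_\qq$-algebras. Then neither of the sets
$$
\{(f,I)\,|\,f\in IB\mbox{ for some }B\in\cC\},\qquad\{(f,I)\,|\,f\in IB\mbox{ for all }B\in\cC\}
$$
is a version of tight closure.
\end{thm}
\begin{proof}
The condition $f\in IB$ is a first-order sentence that can be computed from the pair. By G\"odel's completeness theorem, a pair
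lies outside the first set exactly when the axioms refute this sentence. It lies in the second set exactly when the axioms prove
it. So the complement of the first set is recursively enumerable, and so is the second set. Apply Theorem~\ref{complexity}.
\end{proof}

In particular, even the best behaved algebras of \cite{D} have characteristic zero counterparts that capture more than every
version of tight closure does.

\begin{cor}
There are a pair $(f,I)$ and a big Cohen-Macaulay algebra $B$ over $(R_\qq)_\fm$ such that $B$ is an absolutely integrally closed
domain and $f\in IB$, although $f\notin I^*$ modulo $p$ for all but finitely many $p$.
\end{cor}
\begin{proof}
Fix a homogeneous system of parameters of $R_\qq$. Let $\cC$ be the class of $(R_\qq)_\fm$-algebras that are absolutely integrally
closed domains and on which these parameters form a regular sequence. This class is effectively axiomatized.

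Suppose that $\cP(f,I)$ is infinite. For all but finitely many $p$ in this set, the parameters reduce to a system of parameters of
$R/pR$. For these $p$, Theorem~\ref{seedfacts} gives a balanced big Cohen-Macaulay algebra $B_p$ over $\wh{R/pR}$ that is an
absolutely integrally closed domain with $f\in IB_p$. Let $B$ be a nonprincipal ultraproduct of the $B_p$, as in \cite{S04}. Each
element of $R_\qq$ outside $\fm$ reduces to a unit of $B_p$ for all but finitely many $p$. By \L o\'s's theorem, $B\in\cC$ and
$f\in IB$.

Thus the first set in Theorem~\ref{noclass} contains every pair for which $\cP(f,I)$ is infinite. Since it is not a version of tight
closure, it must also contain a pair for which $\cP(f,I)$ is finite.
\end{proof}

\end{document}
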